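# Gain of regularity for the Schrödinger equation of atoms and molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fundamental solution of the time-dependent Schrödinger equation is studied for finitely many particles in $\mathbb R^3$, of arbitrary masses and charges, which interact through Coulomb forces with one another and with finitely many fixed nuclei. The main result states that at each time $t\ne0$ it is a bounded and continuous function, real analytic away from collisions, with Kato's cusps at collisions. It obeys the $L^1\to L^\infty$ dispersive estimate on bounded time intervals. The gain of regularity comes from an energy estimate under the scaling vector field, switched off particle by particle in a bounded region. The pointwise bound comes from comparing the Dyson series with that of a heat kernel.

## 1. Introduction

The fundamental solution of the Schrödinger equation is well understood when the potential is smooth. It is a smooth function for $t\neq0$ if the potential is subquadratic [Yaj96]. Localized data gain arbitrarily many derivatives [Jen86], [CKS95], and there are analytic versions of this effect [HS90], [MNS09].

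Much less is known about Coulomb potentials. Yajima [Yaj98] proved that the fundamental solution is bounded and continuous for a class of singular potentials which covers one electron. For two or more particles the singularities of the potential fill unbounded subspaces. The kernel of $e^{-tH}$ is still well understood [Sim82]. To our knowledge, however, it has remained open whether the kernel of $e^{-itH}$ is continuous or bounded and, for a molecule with fixed nuclei, whether it is a function at all. Here we settle these questions for every finite Coulomb system. We show moreover that the kernel is real analytic away from collisions.

The regularity is created by dispersion, and none is asked of the data. By comparison, a driven Coulomb system has in general only finitely many time derivatives in $L^2$ [FLLS16], and the spatial analyticity propagated on the torus in [LLO26] leaves point nuclei aside.

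### Formulation

We consider $i\partial_t\psi=H\psi$ on $\mathbb R^{3N}$, where $H=H_0+V$ and
$$
H_0=-\sum_{j=1}^N\mu_j\Delta_{x_j},\qquad 
V=\sum_{j<k}\frac{g_{jk}}{|x_j-x_k|}+\sum_{j,l}\frac{g'_{jl}}{|x_j-R_l|}. \tag{1.1}
$$
Here $\mu_j>0$ are inversely proportional to the masses, the couplings are arbitrary real numbers, and $R_l\in\mathbb R^3$ are the positions of finitely many fixed nuclei, possibly none.

### Local smoothing revisited

The basic smoothing estimate for Coulomb potentials is [KY89]
$$
\int_{\mathbb R}\big\||w|^{-1}e^{it\Delta}f\big\|_{L^2(\mathbb R^3)}^2\,dt\le C\|f\|_{L^2(\mathbb R^3)}^2. \tag{1.2}
$$
Time-averaged estimates of this kind extend to many particles [IO72], [Yaj16], but they give no regularity at a fixed time.

Such regularity has been obtained from repeated commutators with $x\cdot\nabla$; see [Jen86], and [Jen89] for many-body resolvent estimates. This requires control of $(x\cdot\nabla)^nV$ for every $n$. The requirement is met when $V$ is homogeneous, as for an atom, and we claim no novelty for $C^\infty$ smoothing in that case. For a nucleus at $R\neq0$, on the other hand, $(x\cdot\nabla)^n|x-R|^{-1}$ is as singular as $|x-R|^{-n-1}$. The difficulty reflects the dynamics, since a wave may be scattered back and forth between two nuclei.

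### Method of invariant vector fields

Our starting point is Hur's proof [Hur12] of gain of regularity for capillary water waves. She estimates the solution under the scaling vector field, corrects the energy to offset terms with too many derivatives, and uses the equation to turn time derivatives into space derivatives. For the free Schrödinger equation the vector field is
$$
\Gamma=2t\partial_t+x\cdot\nabla .
$$
It maps solutions to solutions, so that
$$
\|(-2itH_0+x\cdot\nabla)^n\psi(t)\|_{L^2}\quad\text{is controlled by}\quad\sum_{m\le n}\|(x\cdot\nabla)^m\psi(0)\|_{L^2}.
$$

Two obstacles arise. The data must be differentiable along $x\cdot\nabla$, which is what limits the gain in [Hur12] to finite order. And $\Gamma$ is not tangent to the singularities of $V$. We remove both by replacing $x\cdot\nabla$ with $\sum_j\xi(x_j)\cdot\nabla_j$, where $\xi(w)=w$ for large $w$, and $\xi=0$ on a ball that contains the nuclei and the data. This field is tangent to all collision planes. We treat all of its powers at once, through its flow at a complex parameter $\theta$, after a Fourier transform in $t$.

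The price is a commutator of full order and without sign. At energy $E$ we take $\theta$ of size $E^{-1/2}$. A second use of the equation then absorbs the commutator, and (1.2) makes the whole Coulomb potential negligible. The outcome is Gevrey regularity of order two in $t$, which the equation turns into analyticity in $x$.

Complex scaling is due to [AC71] and [BC71], its exterior version to [Sim79], and the particle-by-particle distortion to Hunziker [Hun86]. Angles that shrink with the wavelength are familiar from semiclassical analysis [Mar02], and the treatment of the commutator is in the spirit of [Mou81].

### Remarks upon pointwise bounds

The preceding argument is local in space, so the global bound needs a separate one. If $V$ is the Fourier transform of a finite measure, each term of the Dyson series is bounded by a multiple of the modulus of the free kernel [AH76], [JSS91]. Coulomb potentials are not of this type, but they are superpositions of Gaussians. For Gaussians each term is explicit. We show that the $n$-th term is dominated by $2^{3n/4}$ times the same term in imaginary time, with all centers moved to the origin.

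## 2. Formulation and preliminaries

Notation is fixed and two properties of the free operator are recorded. The kernel is then constructed and bounded.

### 2.1. Formulation

Let $d=3N$. Omitting the terms that vanish, we write (1.1) as
$$
V=\sum_\alpha\frac{g_\alpha}{|r_\alpha(x)|},\qquad g_\alpha\ne0,
$$
where the $r_\alpha$ are distinct maps of the form $x_j-x_k$ with $j<k$, or $x_j-R_l$. Put $\mu_\alpha=\mu_j+\mu_k$ in the first case and $\mu_\alpha=\mu_j$ in the second. Let $\ell_\alpha$ be the linear part of $r_\alpha$. The *collision set* and the *cusp function* are
$$
\Sigma=\bigcup_\alpha\{r_\alpha=0\},\qquad G=\sum_\alpha\frac{g_\alpha}{2\mu_\alpha}|r_\alpha| .
$$
The function $G$ is Lipschitz and $H_0G=-V$.

Unmarked norms are those of $L^2$ or of operators on $L^2$. Inner products are linear in the second slot, and $W^{k,p}$ denotes Sobolev spaces. Constants $C$ depend only upon $H$ unless stated otherwise. Hardy's inequality gives
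$$
\||r_\alpha|^{-1}u\|\le 2\|\nabla u\| . \tag{2.1}
$$
Hence $H$ is self-adjoint on $W^{2,2}(\mathbb R^d)$ and bounded below [Kat51].

For $\operatorname{Re}\zeta\ge0$, $\zeta\neq0$, the kernel of $e^{-\zeta H_0}$ is
$$
p_\zeta(x,y)=\prod_j(4\pi\mu_j\zeta)^{-3/2}e^{-|x_j-y_j|^2/(4\mu_j\zeta)} .
$$
We write $K_0(t,x,y)=p_{it}(x,y)$, so that $|K_0|$ is a constant multiple of $|t|^{-d/2}$.

Let $L_0=\max(1,\max_l|R_l|)$. For $L\ge L_0$ let $\chi_L$ be the indicator function of
$$
\mathcal B_L=\{x:\ |x_j|<L\text{ for all }j\}.
$$

### 2.2. Properties of the free operator

**Lemma 2.1.** *For all $E\in\mathbb R$ and $u\in W^{2,2}(\mathbb R^d)$,*
$$
\||r_\alpha|^{-1}u\|^2\le C\|u\|\,\|(H_0-E)u\|. \tag{2.2}
$$

*Proof.* In Jacobi coordinates $H_0=-\mu_\alpha\Delta_{r_\alpha}+H'$, where $H'$ acts in the remaining variables. The unitary group of $H'$ commutes with $|r_\alpha|^{-1}$. So (1.2) gives
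$$
\int_{\mathbb R}\||r_\alpha|^{-1}e^{-itH_0}f\|^2dt\le C\|f\|^2 .
$$
Let $P=H_0-E$ and $\eta>0$. Then $u=i\int_0^\infty e^{-\eta t}e^{-itP}(P-i\eta)u\,dt$, and the Cauchy–Schwarz inequality yields
$$
\||r_\alpha|^{-1}u\|^2\le \frac C\eta\big(\|Pu\|^2+\eta^2\|u\|^2\big).
$$
Optimize in $\eta$. ∎

Let $b=(b_1,\dots,b_N)$ be the Brownian bridge of $H_0$ from $0$ to $0$ on $[0,1]$. That is, $b_j=\sqrt{2\mu_j}\,\mathbf b_j$ for independent standard bridges $\mathbf b_j$ in $\mathbb R^3$.

**Lemma 2.2.** *The random variable $I=\sum_\alpha|g_\alpha|\int_0^1|\ell_\alpha b(s)|^{-1}ds$ satisfies $\mathbb E\,I^n\le C^n\sqrt{n!}$ for $n\ge1$.*

*Proof.* Each $\ell_\alpha b$ is $\sqrt{2\mu_\alpha}$ times a standard bridge in $\mathbb R^3$. Such a bridge is invariant under $s\mapsto1-s$. Its law on $[0,\frac12]$ has density at most $2^{3/2}$ with respect to that of a standard Brownian motion $\mathbf w$. By Minkowski's inequality it therefore suffices to treat $\int_0^1|\mathbf w(s)|^{-1}ds$.

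Newton's theorem gives $\mathbb E|v+\mathbf w(s)|^{-1}\le\mathbb E|\mathbf w(s)|^{-1}\le s^{-1/2}$ for all $v\in\mathbb R^3$. By the Markov property, with $s_0=0$,
$$
\mathbb E\Big(\int_0^1\frac{ds}{|\mathbf w(s)|}\Big)^n
\le n!\int_{0<s_1<\dots<s_n<1}\prod_{m=1}^n\frac{ds_m}{\sqrt{s_m-s_{m-1}}}
\le n!\,e^n\Big(\int_0^\infty\frac{e^{-n\tau}}{\sqrt\tau}d\tau\Big)^n .
$$
The right side equals $n!\,e^n(\pi/n)^{n/2}$, which is at most $C^n\sqrt{n!}$. ∎

### 2.3. Estimates of the Dyson series

**Proposition 2.3.** *There are continuous functions $K_n$, $n\geq1$, on $(0,\infty)\times\mathbb R^d\times\mathbb R^d$ with*
$$
|K_n|\le\frac{(Ct)^{n/2}}{\sqrt{n!}}\,|K_0| \tag{2.3}
$$
*such that $K=\sum_{n\ge0}K_n$ satisfies*
$$
\langle f,e^{-itH}g\rangle=\iint K(t,x,y)\overline{f(x)}g(y)\,dx\,dy\qquad(f,g\in L^1\cap L^2). \tag{2.4}
$$
*If all $r_\alpha$ are linear, then for $\lambda>0$*
$$
K_n(\lambda^2t,\lambda x,\lambda y)=\lambda^{n-d}K_n(t,x,y). \tag{2.5}
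$$

*Proof.* **Step 1: Gaussian potentials.** Fix $0<s_1<\dots<s_n<1$, indices $\alpha_1,\dots,\alpha_n$, and $a_1,\dots,a_n>0$. Let $W_m=\exp(-a_m|r_{\alpha_m}|^2)$ and
$$
S_\zeta=e^{-\zeta(1-s_n)H_0}W_ne^{-\zeta(s_n-s_{n-1})H_0}\cdots W_1e^{-\zeta s_1H_0}.
$$
For $\zeta>0$ the kernel of $S_\zeta$ is $p_\zeta\Theta(\zeta)$, where
$$
\Theta(\zeta)=\mathbb E\prod_{m=1}^nW_m\big(y+s_m(x-y)+\sqrt\zeta\,b(s_m)\big).
$$

Put $v_m=\sqrt{a_m}\,r_{\alpha_m}(y+s_m(x-y))\in\mathbb R^3$, and let $v^1,v^2,v^3\in\mathbb R^n$ collect the Cartesian components of $(v_m)_m$. The three Cartesian components of $(\sqrt{a_m}\,\ell_{\alpha_m}b(s_m))_m$ are independent centered Gaussian vectors in $\mathbb R^n$. They have a common covariance matrix $\frac12M\ge0$, which does not depend upon $x$, $y$ or the $R_l$. Diagonalizing $M$, with eigenvalues $\lambda_1,\dots,\lambda_n\geq0$, we find
$$
\Theta(\zeta)=\prod_{k=1}^n(1+\zeta\lambda_k)^{-3/2}\,
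\exp\Big(-\sum_{c=1}^3v^c\cdot(1+\zeta M)^{-1}v^c\Big). \tag{2.6}
$$

If $\operatorname{Re}\zeta\ge0$ then $|1+\zeta\lambda_k|\ge1$ and $\operatorname{Re}(1+\zeta\lambda_k)^{-1}\ge0$. Since the $v^c$ are real, both factors in (2.6) then have modulus at most one. Hence, for $f,g\in L^1\cap L^2$, both sides of
$$
\langle f,S_\zeta g\rangle=\iint p_\zeta\,\Theta(\zeta)\,\bar f g
$$
are holomorphic in $\operatorname{Re}\zeta>0$ and continuous up to $\zeta=it$. So the identity persists at $\zeta=it$.

From $(1+\tau)^2\le2(1+\tau^2)$ we obtain
$$
|\Theta(it)|\le\prod_k(1+t^2\lambda_k^2)^{-3/4}\le2^{3n/4}\prod_k(1+t\lambda_k)^{-3/2}
=2^{3n/4}\,\mathbb E\prod_me^{-ta_m|\ell_{\alpha_m}b(s_m)|^2}. \tag{2.7}
$$
The last equality is the Gaussian integral (2.6) with $\zeta=t$ and $v^c=0$.

**Step 2: superposition.** Recall that $|r|^{-1}=\int_0^\infty e^{-a|r|^2}(\pi a)^{-1/2}da$. Define
$$
K_n=(-it)^nK_0\sum_{\alpha_1,\dots,\alpha_n}\int_{0<s_1<\dots<s_n<1}\int_{(0,\infty)^n}\Theta(it)\prod_m\frac{g_{\alpha_m}\,da_m}{\sqrt{\pi a_m}}\;ds. \tag{2.8}
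$$
By (2.7) the integrals converge absolutely, and
$$
|K_n|\le|K_0|\,2^{3n/4}t^{n/2}\,\frac{\mathbb E\,I^n}{n!}.
$$
Lemma 2.2 gives (2.3). The majorant in (2.7) is independent of $(x,y)$ and decreasing in $t$, so $K_n$ is continuous. If all $r_\alpha$ are linear, the substitution $a\mapsto\lambda^{-2}a$ in (2.8) gives (2.5).

**Step 3: identification.** Let $V^\Lambda$ and $K_n^\Lambda$ be obtained by restricting every $a$-integral to $(0,\Lambda)$. The potential $V^\Lambda$ is bounded, so its Dyson series converges in norm. By Step 1, (2.4) holds with $H_0+V^\Lambda$ and $\sum_n K_n^\Lambda$ in place of $H$ and $K$.

Let $\Lambda\to\infty$. Then $K_n^\Lambda\to K_n$ pointwise, with the uniform bound (2.3). Also $V^\Lambda u\to Vu$ in $L^2$ for $u\in W^{2,2}$, by (2.1) and dominated convergence. Therefore $e^{-it(H_0+V^\Lambda)}\to e^{-itH}$ strongly [RS80, Theorems VIII.21 and VIII.25], and (2.4) follows. ∎

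Since $H$ is real, the kernel at negative times is $K(-t,x,y)=\overline{K(t,x,y)}$.

## 3. Reformulation and the main result

The Hamiltonian is conjugated by a truncated dilation. The main result is then stated, and the remainders produced by the conjugation are estimated.

### 3.1. Reformulation

Fix $c_0\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ with $c_0(w)=w$ for $|w|\le1$. For $L\ge L_0$ let
$$
c(w)=Lc_0(w/L),\qquad \xi(w)=w-c(w),
$$
and
$$
Y=\sum_jc(x_j)\cdot\nabla_j,\qquad X=\sum_j\xi(x_j)\cdot\nabla_j=x\cdot\nabla-Y .
$$
The field $\xi$ vanishes for $|w|\le L$, and in particular at every nucleus. Its Lipschitz constant $\kappa$ is independent of $L$. Put $\theta_0=1/(8\kappa)$.

For real $|\theta|\le2\theta_0$, the map $w\mapsto w+\theta\xi(w)$ is a diffeomorphism of $\mathbb R^3$ that fixes the ball of radius $L$ pointwise. Thus
$$
(U_\theta u)(x)=u\big(x_1+\theta\xi(x_1),\dots,x_N+\theta\xi(x_N)\big)
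$$
defines an automorphism of $L^2$ and of $W^{2,2}$, and
$$
\chi_LU_\theta=\chi_L=U_\theta^{-1}\chi_L . \tag{3.1}
$$

The chain rule gives $H_\theta:=U_\theta HU_\theta^{-1}=T_\theta+V_\theta$, where
$$
T_\theta=-\sum_j\mu_j\big(A_\theta(x_j)\nabla_j\big)\cdot\big(A_\theta(x_j)\nabla_j\big),\qquad A_\theta=(1+\theta D\xi^{\mathsf T})^{-1},
$$
$$
V_\theta=\sum_\alpha g_\alpha\big[(r_\alpha+\theta\eta_\alpha)\cdot(r_\alpha+\theta\eta_\alpha)\big]^{-1/2}.
$$
Here $\eta_\alpha=\xi(x_j)-\xi(x_k)$ if $r_\alpha=x_j-x_k$, and $\eta_\alpha=\xi(x_j)-\xi(R_l)$ if $r_\alpha=x_j-R_l$. In both cases
$$
|\eta_\alpha|\le\kappa|r_\alpha| , \tag{3.2}
$$
which expresses that $X$ is tangent to the collision planes.

We use the same formulae for complex $|\theta|\le2\theta_0$, with the bilinear dot product and the principal square root.

Differentiating $U_\theta H_0=T_\theta U_\theta$ at $\theta=0$ gives $\partial_\theta T_\theta|_{\theta=0}=[X,H_0]$. The scaling invariance of the free equation is the identity $[x\cdot\nabla,H_0]=-2H_0$. Therefore
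$$
H_\theta=(1-2\theta)H_0-\theta[Y,H_0]+\theta^2Q_\theta+V_\theta, \tag{3.3}
$$
where $\theta^2Q_\theta$ is the Taylor remainder of $T_\theta$.

### 3.2. Statement of the main result

**Theorem 3.1 (The main result).** *Let $H$ be as in (1.1).*

**(a)** *The map $t\mapsto\chi_Le^{-itH}\chi_L$ is smooth in operator norm for $t\ne0$. For all $L\ge L_0$ and $n\geq0$,*
$$
\big\|\partial_t^n(\chi_Le^{-itH}\chi_L)\big\|\le(CL)^{2n+2}\,(2n)!\,(1+|t|^{-1})^{2n+1}. \tag{3.4}
$$

**(b)** *For $t\neq0$ the operator $e^{-itH}$ has a kernel $K(t,x,y)$ which is jointly continuous, and*
$$
|K(t,x,y)-K_0(t,x,y)|\le C|t|^{1/2}e^{C|t|}\,|K_0(t,x,y)|\qquad\text{for all }x,y\in\mathbb R^d. \tag{3.5}
$$

**(c)** *$K$ is smooth on $\mathcal O=\{t\ne0,\ x\notin\Sigma,\ y\notin\Sigma\}$ and real analytic there in $(x,y)$. For each compact subset of $\mathcal O$ there is $C'$ such that, on that subset,*
$$
|\partial_t^n\partial_{x,y}^\nu K|\le (C')^{1+n+|\nu|}(2n)!\,|\nu|!\qquad\text{for all }n\text{ and }\nu. \tag{3.6}
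$$

**(d)** *For each $0<\sigma<1$, the function $e^{-G(x)-G(y)}K(t,x,y)$ is smooth in $t\ne0$ with values in $C^{1,\sigma}_{\rm loc}(\mathbb R^{2d})$. In particular $K$ is locally Lipschitz for $t\neq0$.*

**(e)** *If there is no fixed nucleus, or only one, then $K$ is real analytic in $(t,x,y)$ on $\mathcal O$.*

**Corollary 3.2.** *Let $\psi_0\in L^2$, $\psi(t)=e^{-itH}\psi_0$ and $t\ne0$.*

1. *$\|\psi(t)\|_{L^\infty}\le Ce^{C|t|}|t|^{-3N/2}\|\psi_0\|_{L^1}$.*
2. *If $\psi_0$ has compact support, then $\psi(t)$ is real analytic on $\mathbb R^d\setminus\Sigma$.*
3. *If $(1+|x|)^{2n+3}\psi_0\in L^2$, then $\psi(t)\in W^{2n,2}_{\rm loc}(\mathbb R^d\setminus\Sigma)$.*
4. *If $|t|$ is small, then for every $y$ the function $K(t,\cdot,y)$ is not $C^1$ in any neighborhood of any point of $\Sigma$.*

For $N=1$, the boundedness and continuity in (b) are due to Yajima [Yaj98]. Part (d) carries over to the propagator the cusp structure known for eigenfunctions [Kat57], [HHS01]. The last assertion of the corollary shows that the exceptional set in (c) cannot be made smaller. Part (e) covers atoms, and molecules whose nuclei are all treated as quantum particles.

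Spin and statistics do not affect the upper bounds, since the kernel in a symmetry sector is a finite combination of permuted copies of $K$. The factor $e^{C|t|}$ in the dispersive estimate cannot be replaced by a constant in general, as the ground state of hydrogen shows.

We do not know whether the Gevrey order two in $t$ is optimal for several fixed nuclei. The weight in the third assertion is not meant to be sharp, and we do not prove analyticity for data that merely decay exponentially.

### 3.3. Estimates of $Q_\theta$ and $V_\theta$

**Lemma 3.3.** *The map $\theta\mapsto H_\theta$ is holomorphic in $|\theta|<2\theta_0$ with values in the bounded operators from $W^{2,2}$ to $L^2$. For $|\theta|\le\theta_0$, $E\in\mathbb R$ and $u\in W^{2,2}$,*
$$
\|[Y,H_0]u\|+\|Q_\theta u\|\le C(\|H_0u\|+\|u\|), \tag{3.7}
$$
$$
\|V_\theta u\|^2\le C\|u\|\,\|(H_0-E)u\|, \tag{3.8}
$$
$$
\|Yu\|+\|Y^*u\|\le C(L\|\nabla u\|+\|u\|), \tag{3.9}
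$$
*where $C$ is independent of $L\geq L_0$.*

*Proof.* We have $|\nabla^kc|\le C_kL^{1-k}$ and $L\ge1$. This gives (3.9) and the bound for $[Y,H_0]$.

For $|\theta|\le2\theta_0$, the matrix $A_\theta$ and its gradient are holomorphic in $\theta$ and bounded uniformly in $L$. So $\|T_\theta u\|\le C(\|H_0u\|+\|u\|)$ there. Cauchy's estimates give the bound for $Q_\theta$.

By (3.2),
$$
(r_\alpha+\theta\eta_\alpha)\cdot(r_\alpha+\theta\eta_\alpha)=|r_\alpha|^2(1+\omega_\alpha),
$$
where $\omega_\alpha$ is a polynomial in $\theta$ with coefficients in $L^\infty$, and $|\omega_\alpha|\le9/16$ for $|\theta|\le2\theta_0$. Hence $V_\theta$ is holomorphic, by (2.1), and $|V_\theta|\le2\sum_\alpha|g_\alpha||r_\alpha|^{-1}$. Now (3.8) follows from Lemma 2.1. ∎

## 4. Gain of regularity

An energy estimate is proved for $H_\theta$ at high energy. It is converted first into regularity in time and then into regularity in space.

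### 4.1. Energy estimates under the scaling field

**Proposition 4.1.** *There are $\varepsilon\in(0,1)$ and $\gamma_0\ge1$, depending only upon $H$, with the following property. Let $L\ge L_0$ and $E>0$ satisfy*
$$
\gamma:=\varepsilon\sqrt E/L\ge\gamma_0 .
$$
*If $|\theta|\le\gamma/E$ and $|z-E|\le2\gamma$, then for all $u\in W^{2,2}$*
$$
\|(H_0-E)u\|\le2\|(H_\theta-z)u\|+C\gamma\|u\|, \tag{4.1}
$$
$$
\|(H_\theta-z)u\|\ge\Big(2E\operatorname{Im}\theta+\operatorname{Im}z-\frac\gamma2\Big)\|u\| . \tag{4.2}
$$

*Proof.* The constants $C$ below are independent of $\varepsilon$ and $\gamma_0$. Note that
$$
1\le\gamma\le E,\qquad |\theta|E\le\gamma,\qquad|\theta|\le\frac{\varepsilon}{L\sqrt E}\le\varepsilon .
$$
We take $\varepsilon\le\theta_0$ and normalize $\|u\|=1$. Put $f=(H_\theta-z)u$, $P=H_0-E$ and $p=\|Pu\|$.

By (3.3), (3.7) and (3.8),
$$
p\le\|f\|+2\gamma+C|\theta|(p+E)+Cp^{1/2}.
$$
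If $\varepsilon$ is small then $C|\theta|p\le p/4$. Also $Cp^{1/2}\le p/4+C^2$. This proves (4.1).

The right side of (4.2) is less than $4\gamma$, so we may assume $\|f\|\le4\gamma$. Then (4.1) gives
$$
p\le C\gamma,\qquad\|H_0u\|\le CE,\qquad\|\nabla u\|\le C\sqrt E . \tag{4.3}
$$
We pair (3.3) with $u$ and take imaginary parts. Since $H_0=E+P$ and $\langle u,H_0u\rangle$ is real,
$$
-\operatorname{Im}\langle u,f\rangle=2E\operatorname{Im}\theta+\operatorname{Im}z+e_1+e_2+e_3+e_4,
$$
where
$$
\begin{aligned}
e_1&=2\operatorname{Im}\theta\,\langle u,Pu\rangle, & e_2&=\operatorname{Im}\big(\theta\langle u,[Y,H_0]u\rangle\big),\\
e_3&=-\operatorname{Im}\big(\theta^2\langle u,Q_\theta u\rangle\big), & e_4&=-\operatorname{Im}\langle u,V_\theta u\rangle .
\end{aligned}
$$
By (4.3), (3.7) and (3.8),
$$
|e_1|\le C\varepsilon\gamma,\qquad|e_3|\le C|\theta|^2E\le C\varepsilon\gamma,\qquad|e_4|\le C\gamma^{1/2}.
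$$

For $e_2$ we use
$$
\langle u,[Y,H_0]u\rangle=\langle u,[Y,P]u\rangle=\langle Y^*u,Pu\rangle-\langle Pu,Yu\rangle ,
$$
which extends from $C_c^\infty$ to $W^{2,2}$ by density. By (3.9) and (4.3),
$$
|e_2|\le\frac{\varepsilon}{L\sqrt E}\cdot CL\sqrt E\cdot C\gamma\le C\varepsilon\gamma .
$$

The four errors thus total at most $C(\varepsilon+\gamma_0^{-1/2})\gamma$. This is at most $\gamma/2$ if $\varepsilon$ is small and $\gamma_0$ is large. Since $|\langle u,f\rangle|\le\|f\|$, we obtain (4.2). ∎

**Remark 4.2 (The top-order term).** Estimated through (3.7), the term $e_2$ would be of size $C\gamma$, as large as the good term $2E\operatorname{Im}\theta$. It becomes small only because it is a commutator with $P$, so that the equation can be used again. This is the stationary counterpart of correcting the energy. The step needs $p\le C\gamma$, and Hardy's inequality alone would give only $p\le C\sqrt E$. That is why Lemma 2.1 is required.

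**Corollary 4.3.** *For $L$, $E$, $\gamma$ as above, $\chi_L(H-z)^{-1}\chi_L$ extends holomorphically from $\operatorname{Im}z>0$ to the disc $|z-E|<\gamma$. On this disc its norm is at most $4/\gamma$.*

*Proof.* The set
$$
\Omega=\{(\theta,z):\ |\theta|<\gamma/E,\ \ |z-E|<2\gamma,\ \ 2E\operatorname{Im}\theta+\operatorname{Im}z>\gamma/2\}
$$
is open and convex. By (4.1) and (4.2), the operator $H_\theta-z:W^{2,2}\to L^2$ is bounded below, locally uniformly on $\Omega$. It is invertible at $(0,E+i\gamma)\in\Omega$, because $H$ is self-adjoint. By the method of continuity it is invertible throughout $\Omega$. Hence
$$
\mathcal R(\theta,z)=\chi_L(H_\theta-z)^{-1}\chi_L
$$
is holomorphic on $\Omega$.

Let $z$ be near $E+i\gamma$. For small real $\theta$, (3.1) gives $\mathcal R(\theta,z)=\chi_L(H-z)^{-1}\chi_L$. By the identity theorem the same holds for every $\theta$ with $(\theta,z)\in\Omega$, and in particular for $\theta_*=7i\gamma/(8E)$.

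The function $\mathcal R(\theta_*,\cdot)$ is holomorphic on $\{|z-E|<2\gamma,\ \operatorname{Im}z>-5\gamma/4\}$. By the identity theorem again, it equals $\chi_L(H-z)^{-1}\chi_L$ on the upper half of this set. If $|z-E|<\gamma$, the factor on the right of (4.2) at $\theta=\theta_*$ is at least $\gamma/4$. ∎

### 4.2. Regularity in time

*Proof of Theorem 3.1(a).* By taking adjoints we may assume $t>0$. Write $\gamma(E)=\varepsilon\sqrt E/L$ and $E_0=(\gamma_0L/\varepsilon)^2$.

The extensions in Corollary 4.3 agree on overlapping discs, since each overlap is connected and meets the upper half-plane. They define a holomorphic function $\mathcal R(z)$ on the union of the discs $|z-E|<\gamma(E)$, $E\ge E_0$. On the same set let
$$
\rho(z)=\frac1{2\pi i}\big(\mathcal R(z)-\mathcal R(\bar z)^*\big).
$$
It is holomorphic, and $\|\rho(z)\|\le2/\gamma(E)$ on the disc about $E$. By Stone's formula, in the weak sense,
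$$
\chi_Le^{-itH}\chi_L=\chi_Le^{-itH}\mathbf 1_{(-\infty,E_0]}(H)\chi_L+\lim_{E_1\to\infty}\int_{E_0}^{E_1}e^{-itE}\rho(E)\,dE .
$$
As $H$ is bounded below, the $n$-th time derivative of the first term has norm at most $(CL)^{2n}$.

In the second term we move the contour. The new contour is the segment from $E_0$ to $E_0-\frac i2\gamma(E_0)$, followed by the curve $z=E-\frac i2\gamma(E)$, $E\ge E_0$. The closing vertical segment at $E_1$ contributes at most $2/(t\gamma(E_1))$, which tends to zero.

On the new contour we may differentiate under the integral sign. Since $|z|\le2\operatorname{Re}z$ there, the initial segment contributes at most $(2E_0)^n$ to the $n$-th derivative. The curve contributes at most
$$
C\int_{E_0}^\infty(2E)^ne^{-t\gamma(E)/2}\frac{dE}{\gamma(E)}
\le(CL)^{2n+2}\int_0^\infty\gamma^{2n}e^{-t\gamma/2}d\gamma
=(CL)^{2n+2}(2n)!\Big(\frac2t\Big)^{2n+1}.
$$
Adding the three contributions gives (3.4). ∎

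### 4.3. Regularity in space

*Proof of Theorem 3.1(b).* This follows from Proposition 2.3, since $\sum_{n\ge1}a^n/\sqrt{n!}\le\sqrt2\,a\,e^{a^2}$ for $a\ge0$. ∎

*Proof of Theorem 3.1(c) and (d).* Fix $L\geq L_0$ and a compact interval $J\subset\mathbb R\setminus\{0\}$. In this proof constants may depend upon $L$, $J$ and the compact sets chosen, but not upon $n$ or $t\in J$.

**Step 1: an elliptic equation.** Let $F_n=(i\partial_t)^n(\chi_Le^{-itH}\chi_L)$. By (3.4) there is $B\geq1$ with $\|F_n\|\le B^{2n+2}(2n)!$ on $J$.

If $\eta\in C_c^\infty(\mathcal B_L)$, then $\eta$ is in the domain of $H$ and $H\eta$ is supported in $\mathcal B_L$. Differentiating $e^{-itH}\eta$ and $e^{itH}\eta$ in $t$, we get
$$
F_nH\eta=F_{n+1}\eta,\qquad\langle H\eta,F_n\phi\rangle=\langle\eta,F_{n+1}\phi\rangle\qquad(\phi\in L^2). \tag{4.4}
$$

We now add a variable $s$. For $|s|\le\delta:=1/(4B)$ define
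$$
\mathcal F_n(s)=\sum_{m\ge0}\frac{s^{2m}}{(2m)!}F_{n+m}.
$$
Since $(2n+2m)!\le2^{2n+2m}(2n)!(2m)!$, the series converges, and
$$
\|\mathcal F_n(s)\|\le M_n:=C(2B)^{2n}(2n)! .
$$
Moreover $\partial_s^2\mathcal F_n=\mathcal F_{n+1}$. By (4.4), for each $\phi\in L^2$ the function $u(s,x)=(\mathcal F_n(s)\phi)(x)$ solves
$$
(-\partial_s^2+H)u=0\quad\text{in }(-\delta,\delta)\times\mathcal B_L \tag{4.5}
$$
in the sense of distributions.

**Step 2: a square-integrable kernel.** Let $\mathcal D=(-\delta/2,\delta/2)\times\mathcal B_{L/2}$. By Lemma A.1, $u$ is continuous and $\sup_{\mathcal D}|u|\le CM_n\|\phi\|$.

Let $(\phi_k)$ be an orthonormal basis of $L^2(\mathcal B_L)$, and let $u_k$ be the corresponding solutions. By Bessel's inequality, $\sum_k|u_k|^2\le(CM_n)^2$ at each point of $\mathcal D$. So $\phi\mapsto u$ is a Hilbert–Schmidt operator from $L^2(\mathcal B_L)$ to $L^2(\mathcal D)$. Its kernel $k_n(s,x,y)$ satisfies
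$$
\|k_n\|_{L^2(\mathcal D\times\mathcal B_L)}\le CM_n .
$$

**Step 3: regularity in both variables.** Test $k_n$ against products $\eta_0(s)\eta_1(x)\eta_2(y)$, whose span is dense in the test functions. Since $H$ is real, the two identities in (4.4) give $H_yk_n=\partial_s^2k_n=H_xk_n$. Hence
$$
(-2\partial_s^2+H_x+H_y)k_n=0\quad\text{in }\mathcal D\times\mathcal B_L .
$$

Apply Lemma A.1 again. The function $k_n$ is continuous, and $e^{-G(x)-G(y)}k_n$ has $C^{1,\sigma}$ norm at most $CM_n$ on compact subsets. On compact subsets where $x,y\notin\Sigma$,
$$
|\partial^\nu k_n|\le C^{1+|\nu|}|\nu|!\,M_n .
$$
By continuity in $s$, the function $K^{(n)}(t,x,y):=(-i)^nk_n(0,x,y)$ is the kernel of $\partial_t^n(\chi_Le^{-itH}\chi_L)$ on $\mathcal B_{L/2}\times\mathcal B_L$. In particular $K^{(0)}=K$ there.

**Step 4: time derivatives.** In the sense of distributions in $(x,y)$,
$$
K^{(n)}(t+h)-K^{(n)}(t)-hK^{(n+1)}(t)=\int_0^h(h-\tau)K^{(n+2)}(t+\tau)\,d\tau .
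$$
The bounds of Step 3 are uniform on $J$, so the right side is $O(h^2)$ in each of the norms considered there. Thus $K^{(n)}=\partial_t^nK$ in those norms. Since $L$ and $J$ are arbitrary, (c) and (d) follow. ∎

*Proof of Theorem 3.1(e).* After a translation all $r_\alpha$ are linear. By conjugation it suffices to work near a point $(t_0,x_0,y_0)\in\mathcal O$ with $t_0>0$. We use the flow of the untruncated scaling field. By (2.5),
$$
\Phi(\lambda,x,y):=K(\lambda^2t_0,\lambda x,\lambda y)=\sum_{n\ge0}\lambda^{n-d}K_n(t_0,x,y).
$$
By (2.3) the series is holomorphic and bounded in $|\lambda-1|<\frac12$, uniformly in $(x,y)$. So, near $(1,x_0,y_0)$,
$$
|\partial_\lambda^n\Phi|\le C^{1+n}n!,\qquad|\partial_{x,y}^\nu\Phi|\le C^{1+|\nu|}|\nu|!,
$$
where the second bound comes from (3.6). Moreover $\Phi$ is smooth there by (c). Lemma A.2 shows that $\Phi$ is real analytic. Finally, $(\lambda,x,y)\mapsto(\lambda^2t_0,\lambda x,\lambda y)$ is an analytic change of coordinates. ∎

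*Proof of Corollary 3.2.* The first assertion follows from (3.5). For the second, take $L$ so large that $\chi_L\psi_0=\psi_0$, and apply Lemma A.1 to (4.5) with $n=0$ and $\phi=\psi_0$. Then $\psi(t)=u(0,\cdot)$ is real analytic on $\mathcal B_L\setminus\Sigma$, and $L$ may be arbitrarily large.

For the third, fix $L$ and write $\psi_0=\sum_{k\geq0}\psi_k$, where $\psi_0$ is cut along $\mathcal B_L$ and the shells $\mathcal B_{2^kL}\setminus\mathcal B_{2^{k-1}L}$. The $k$-th piece has norm $O(2^{-k(2n+3)})$. Apply (3.4) to it with $2^kL$ in place of $L$. The resulting series shows that $\chi_L\psi$ is a $C^n$ function of $t\ne0$ with values in $L^2$. Hence $H^n\psi=(i\partial_t)^n\psi$ is locally square integrable away from $\Sigma$, and interior elliptic regularity applies.

For the fourth, (3.5) shows that $K$ has no zeros when $|t|$ is small. Suppose $K(t,\cdot,y)$ were $C^1$ near some $x_0\in\Sigma$. By (d), $e^G$ would then be a quotient of $C^1$ functions with nonvanishing denominator, so $G$ would be $C^1$ near $x_0$. But every neighborhood of $x_0$ contains points at which exactly one $r_\alpha$ vanishes, and $G$ is not differentiable at such points. ∎

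## Appendix A. Auxiliary elliptic estimates

The first lemma is standard. The substitution in its proof is the one used for eigenfunctions in [HHS01].

**Lemma A.1.** *Let $(\mathcal L,\mathcal G)$ be either $(-\partial_s^2+H,\ G(x))$ or $(-2\partial_s^2+H_x+H_y,\ G(x)+G(y))$. Let $\Omega'\Subset\Omega$ be open sets and let $0<\sigma<1$. If $u\in L^2(\Omega)$ and $\mathcal Lu=0$ in the sense of distributions, then*
$$
\|e^{-\mathcal G}u\|_{C^{1,\sigma}(\Omega')}\le C'\|u\|_{L^2(\Omega)} .
$$
*If $\overline{\Omega'}$ avoids the singularities of the potential, then also*
$$
\sup_{\Omega'}|\partial^\nu u|\le(C')^{1+|\nu|}|\nu|!\,\|u\|_{L^2(\Omega)}\quad\text{for all }\nu .
$$
*The constant $C'$ is independent of $u$ and $\nu$.*

*Proof.* After rescaling the coordinates, $\mathcal L=-\Delta+\mathcal V$, where $\Delta\mathcal G=\mathcal V$ and $\nabla\mathcal G$ is bounded. Note that $\mathcal V$ and $\nabla^2\mathcal G$ are locally square integrable.

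By (2.1) and duality, $\mathcal Vu\in W^{-1,2}_{\rm loc}$, so $u\in W^{1,2}_{\rm loc}$. By (2.1) again, $\mathcal Vu\in L^2_{\rm loc}$, so $u\in W^{2,2}_{\rm loc}$. The product rule therefore applies to $\varphi=e^{-\mathcal G}u$ and gives
$$
\Delta\varphi=-2\nabla\mathcal G\cdot\nabla\varphi-|\nabla\mathcal G|^2\varphi .
$$
The coefficients are bounded. So $\varphi\in W^{1,q}_{\rm loc}$ implies $\varphi\in W^{2,q}_{\rm loc}$ for $1<q<\infty$, with estimates. Starting from $q=2$, finitely many applications of the Sobolev embedding give the first bound.

Away from the singularities, $\mathcal L$ is elliptic with analytic coefficients, so $u$ is real analytic there [Hör63, Theorem 7.5.1]. Thus each solution satisfies $\sup_{\Omega'}|\partial^\nu u|\le j^{1+|\nu|}|\nu|!$ for all $\nu$, with some integer $j$. The solutions form a closed subspace of $L^2(\Omega)$, and for each $j$ these inequalities define a closed, convex and symmetric subset of it. By Baire's theorem one of these subsets contains a ball about the origin. This is the second bound. ∎

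**Lemma A.2** ([Bro61]). *Let $\Phi(\lambda,w)$ be smooth on a product of open sets. Suppose that $|\partial_\lambda^n\Phi|\le C^{1+n}n!$ and $|\partial_w^\nu\Phi|\le C^{1+|\nu|}|\nu|!$ on the whole product, for all $n$ and $\nu$. Then $\Phi$ is real analytic.*

## References

[AC71] J. Aguilar and J.-M. Combes, *A class of analytic perturbations for one-body Schrödinger Hamiltonians*, Comm. Math. Phys. **22** (1971), 269–279.

[AH76] S. Albeverio and R. Høegh-Krohn, *Mathematical theory of Feynman path integrals*, Lecture Notes in Math. 523, Springer, 1976.

[BC71] E. Balslev and J.-M. Combes, *Spectral properties of many-body Schrödinger operators with dilatation-analytic interactions*, Comm. Math. Phys. **22** (1971), 280–294.

[Bro61] F. E. Browder, *Real analytic functions on product spaces and separate analyticity*, Canad. J. Math. **13** (1961), 650–656.

[CKS95] W. Craig, T. Kappeler, and W. Strauss, *Microlocal dispersive smoothing for the Schrödinger equation*, Comm. Pure Appl. Math. **48** (1995), 769–860.

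[FLLS16] S. Fournais, J. Lampart, M. Lewin, and T. Østergaard Sørensen, *Coulomb potentials and Taylor expansions in time-dependent density functional theory*, arXiv:1603.02219.

[HHS01] M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, and T. Østergaard Sørensen, *Electron wavefunctions and densities for atoms*, Ann. Henri Poincaré **2** (2001), 77–100.

[Hör63] L. Hörmander, *Linear partial differential operators*, Springer, 1963.

[HS90] N. Hayashi and S. Saitoh, *Analyticity and smoothing effect for the Schrödinger equation*, Ann. Inst. H. Poincaré Phys. Théor. **52** (1990), 163–173.

[Hun86] W. Hunziker, *Distortion analyticity and molecular resonance curves*, Ann. Inst. H. Poincaré Phys. Théor. **45** (1986), 339–358.

[Hur12] V. M. Hur, *Gain of regularity for water waves with surface tension*, arXiv preprint, October 2012.

[IO72] R. J. Iorio and M. O'Carroll, *Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials*, Comm. Math. Phys. **27** (1972), 137–145.

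[Jen86] A. Jensen, *Commutator methods and a smoothing property of the Schrödinger evolution group*, Math. Z. **191** (1986), 53–59.

[Jen89] A. Jensen, *High energy resolvent estimates for generalized many-body Schrödinger operators*, Publ. Res. Inst. Math. Sci. **25** (1989), 155–167.

[JSS91] J.-L. Journé, A. Soffer, and C. D. Sogge, *Decay estimates for Schrödinger operators*, Comm. Pure Appl. Math. **44** (1991), 573–604.

[Kat51] T. Kato, *Fundamental properties of Hamiltonian operators of Schrödinger type*, Trans. Amer. Math. Soc. **70** (1951), 195–211.

[Kat57] T. Kato, *On the eigenfunctions of many-particle systems in quantum mechanics*, Comm. Pure Appl. Math. **10** (1957), 151–177.

[KY89] T. Kato and K. Yajima, *Some examples of smooth operators and the associated smoothing effect*, Rev. Math. Phys. **1** (1989), 481–496.

[LLO26] A. B. Lauritsen, M. Lewin, and J. Oldenburg, *The inverse problem of time-dependent density functional theory on the torus*, arXiv:2609.08984.

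[Mar02] A. Martinez, *Resonance free domains for non globally analytic potentials*, Ann. Henri Poincaré **3** (2002), 739–756.

[MNS09] A. Martinez, S. Nakamura, and V. Sordoni, *Analytic wave front set for solutions to Schrödinger equations*, Adv. Math. **222** (2009), 1277–1307.

[Mou81] E. Mourre, *Absence of singular continuous spectrum for certain self-adjoint operators*, Comm. Math. Phys. **78** (1981), 391–408.

[RS80] M. Reed and B. Simon, *Methods of modern mathematical physics I*, revised edition, Academic Press, 1980.

[Sim79] B. Simon, *The definition of molecular resonance curves by the method of exterior complex scaling*, Phys. Lett. A **71** (1979), 211–214.

[Sim82] B. Simon, *Schrödinger semigroups*, Bull. Amer. Math. Soc. **7** (1982), 447–526.

[Yaj96] K. Yajima, *Smoothness and non-smoothness of the fundamental solution of time dependent Schrödinger equations*, Comm. Math. Phys. **181** (1996), 605–629.

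[Yaj98] K. Yajima, *Boundedness and continuity of the fundamental solution of the time dependent Schrödinger equation with singular potentials*, Tohoku Math. J. **50** (1998), 577–595.

[Yaj16] K. Yajima, *Existence and regularity of propagators for multi-particle Schrödinger equations in external fields*, Comm. Math. Phys. **347** (2016), 103–126.
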